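\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\pt}{\mathbin{\hat\otimes}}
\newcommand{\en}[1]{\|#1\|_{\exp}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\capa}{cap}

\title{Coulomb gases on a Weil--Petersson quasicircle\\ in an external potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

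\begin{document}
\maketitle

\begin{abstract}
We prove the free energy expansion up to $o(1)$, and the central limit theorem for linear statistics, for a Coulomb gas in a one-cut potential on an arbitrary Weil--Petersson quasicircle, at every inverse temperature $\beta>0$. Johansson and Wolfs obtained the expansion for curves and potentials of class $C^{11,\alpha}$. For $\beta\le2$, we only require the test function and the logarithm of the equilibrium density to have finite Dirichlet energy. For $\beta>2$, we require them to be H\"older continuous with an exponent above $\max\{1/2,1-2/\beta\}$, and we show that the expansion can fail for every exponent below this threshold. We also prove that the determinant of the weighted Grunsky operator in the constant term does not depend on the potential: it is always given by the Loewner energy of the curve.
\end{abstract}

\section{Introduction}

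Fix a rectifiable Jordan curve $\gamma\subset\C$, a continuous potential $V:\gamma\to\R$ and $\beta>0$. The Coulomb gas on $\gamma$ has the partition function
\[
Z_{n,\beta}^{\gamma,V}=\frac1{n!}\int_{\gamma^n}\prod_{k<l}|z_k-z_l|^\beta\prod_{k=1}^n e^{-\frac\beta2nV(z_k)}|dz_k|,
\]
and $\E_{n,\beta}^{\gamma,V}$ denotes expectation for the probability measure proportional to the integrand. For a signed measure $\nu$, write $U^\nu(z)=-\int\log|z-\zeta|\,d\nu(\zeta)$ and $I[\nu]=\int U^\nu d\nu$. The \textit{equilibrium measure} $\mu=\mu_{\gamma,V}$ is the probability measure on $\gamma$ that minimizes $I_V[\mu]=I[\mu]+\int Vd\mu$, see \cite{ST}.

Let $m$ be normalized arc length on the unit circle $\T$, and let $H^{1/2}(\T)$ be the space of functions with $\|f\|_{1/2}^2=\sum_{k\in\Z}|k||\hat f_k|^2<\infty$. Let $\phi_+$ and $\phi_-$ map the interior and exterior of $\T$ conformally onto those of $\gamma$, with $\phi_-(u)\sim\capa(\gamma)u$ at infinity. We write $H^{1/2}(\gamma)$ for the real functions $f$ on $\gamma$ with finite \textit{Dirichlet energy}
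\[
\Dir(f)=\tfrac12\big(\|f\circ\phi_+\|_{1/2}^2+\|f\circ\phi_-\|_{1/2}^2\big)=\frac1{4\pi}\int_{\C\setminus\gamma}|\nabla f_{\rm ext}|^2dxdy.
\]
Here $f_{\rm ext}$ is the harmonic extension to both sides. The associated bilinear form is $\Dir(f,g)$. Set
\[
s_\beta=\max\Big\{\frac12,1-\frac2\beta\Big\},\qquad
\mathcal X_\beta(\gamma)=\begin{cases}H^{1/2}(\gamma),&\beta\le2,\\ \bigcup_{s_\beta<s<1}C^{s}(\gamma),&\beta>2,\end{cases}
\]
where $C^s(\gamma)$ is the space of real H\"older functions of exponent $s$. The curves with finite Loewner energy $I^L(\gamma)$ are the \textit{Weil--Petersson quasicircles} \cite{Wang}. They include all $C^{1,s}$ curves with $s>1/2$, but need not be $C^1$, see \cite{Bishop}. Our hypothesis is the following.

\begin{assum}\label{ass}
The curve $\gamma$ is a Weil--Petersson quasicircle, $V$ is continuous, and $d\mu_{\gamma,V}=w\,|dz|$ with $\log w\in\mathcal X_\beta(\gamma)$.
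\end{assum}

Our first aim is to expand $\log Z_{n,\beta}^{\gamma,V}$ up to $o(1)$ under Assumption \ref{ass}. For $V=0$, the expansion was predicted in \cite{WZ}. Johansson \cite{J22} proved it at $\beta=2$ for all Weil--Petersson quasicircles, and Courteaut and Johansson \cite{CJ} proved it at every $\beta$ for $C^{12,\alpha}$ curves. The closest work is that of Johansson and Wolfs \cite{JW}, who allow a one-cut potential and assume that $\gamma$ and $V$ are $C^{11,\alpha}$. They raise the problem of finding the optimal conditions.
\medbreak

Our second aim is a central limit theorem for $\sum_kg(z_k)$ with $g\in\mathcal X_\beta(\gamma)$. In \cite{JW} this is proved for $\gamma,V\in C^{7,\alpha}$ and $g\in C^{4,\alpha}$. More is known for the circular $\beta$-ensemble, that is, for $\gamma=\T$ and $V=0$. There, exponential moments converge for $g\in C^{1,\alpha}$ at every $\beta$ \cite{J88}, and Gorbunov \cite{Gor} reached $H^{1/2}$ for $\beta\le2$. Jiang and Matsumoto \cite{JM} proved central limit theorems at or near $H^{1/2}$ for $\beta=1,4$, and Lambert \cite{Lam} showed that $H^{1/2}$ does not suffice at $\beta=4$. For general $\beta>2$, our result appears to be new even on the circle. On the real line, the preprint \cite{Zhang} states a variance bound and a central limit theorem in $H^{1/2+\eps}$ for the Gaussian $\beta$-ensemble. We do not use it; on the circle, \eqref{bragg} below excludes such a variance bound for $\beta>4$ and small $\eps$.

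\section{Main results}

The Grunsky operator $B=(\sqrt{kl}\,a_{kl})_{k,l\ge1}$ is defined by
\begin{equation}\label{grunsky}
\log\frac{\phi_-(u)-\phi_-(v)}{u-v}=\log\capa(\gamma)-\sum_{k,l\ge1}a_{kl}u^{-k}v^{-l},\qquad|u|,|v|>1.
\end{equation}
The curve is a quasicircle if and only if $\|B\|<1$, see \cite[\S9.4]{Pom}. It is Weil--Petersson if and only if $B$ is in addition Hilbert--Schmidt, and then $I^L(\gamma)=-12\log\det(I-BB^*)$, see \cite{TT,Wang}. We normalize the partition function as in \cite{JW}:
\[
\bar Z_{n,\beta}^{\gamma,V}=Z_{n,\beta}^{\gamma,V}\exp\Big(\frac\beta2n^2I_V[\mu]+\Big(1-\frac\beta2\Big)nS[\mu]\Big),\qquad S[\mu]=\int\log w\,d\mu.
\]
The reference value is $\bar Z_{n,\beta}^{\T,0}=(2\pi)^{\beta n/2}\,\Gamma(1+\frac{\beta n}2)/\big(n!\,\Gamma(1+\frac\beta2)^n\big)$.

\begin{thm}\label{PF}
Let $\beta>0$ and suppose that Assumption \ref{ass} holds. Then
\[
\lim_{n\to\infty}\log\frac{\bar Z_{n,\beta}^{\gamma,V}}{\bar Z_{n,\beta}^{\T,0}}=\frac{I^L(\gamma)}{24}+\frac12\bigg(\sqrt{\frac2\beta}-\sqrt{\frac\beta2}\bigg)^2\Dir(\log w).
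\]
\end{thm}

If $\gamma$ and $V$ are $C^{1,s}$ and $V$ is one-cut, meaning that $w>0$ on $\gamma$, then $\log w\in C^s(\gamma)$ by Kellogg's theorem; see the proof of \cite[Prop.~3.4]{JW}. Hence $C^{11,\alpha}$ in \cite[Thm.~2.1]{JW} can be replaced by $C^{1,s}$ for any $s>s_\beta$.

In \cite{JW}, the first term of the limit is $-\frac12\log\det(I+K_\T^{\gamma,V})$, where $K_\T^{\gamma,V}$ is a weighted Grunsky operator, and it is related to the Loewner energy for $V=0$. Proposition \ref{K} shows that this determinant equals $e^{-I^L(\gamma)/12}$ for every $V$.

\begin{thm}\label{Sz}
Let $\beta>0$, suppose that Assumption \ref{ass} holds, and let $g\in\mathcal X_\beta(\gamma)$. Then
\[
\lim_{n\to\infty}\log\E_{n,\beta}^{\gamma,V}\Big[e^{\sum_kg(z_k)-n\int gd\mu}\Big]=\Big(1-\frac2\beta\Big)\Dir(g,\log w)+\frac1\beta\Dir(g).
\]
\end{thm}

Applying this to the multiples of $g$, we see that $\sum_kg(z_k)-n\int gd\mu$ is asymptotically normal with mean $(1-\frac2\beta)\Dir(g,\log w)$ and variance $\frac2\beta\Dir(g)$.
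\medbreak

For $\beta<2$, Assumption \ref{ass} asks exactly that the limit in Theorem \ref{PF} be finite. The next two results show that the free energy itself can diverge when the assumption is relaxed.

\begin{thm}\label{conv}
Let $\beta>0$. If the rectifiable Jordan curve $\gamma$ is not a Weil--Petersson quasicircle, then
\[
\lim_{n\to\infty}\frac{Z_{n,\beta}^{\gamma,0}}{\capa(\gamma)^{\beta n(n-1)/2+n}\,Z_{n,\beta}^{\T,0}}=\infty.
\]
\end{thm}

For a Weil--Petersson quasicircle and $V=0$, this quotient is $\bar Z_{n,\beta}^{\gamma,0}/\bar Z_{n,\beta}^{\T,0}$, and $\log w\in H^{1/2}(\gamma)$ holds automatically. Thus, for every $\beta\le2$, boundedness of the quotient characterizes these curves. The case $\beta=2$ is due to \cite{J22}.

\begin{thm}\label{sharp}
Let $\beta\ne2$ and $0<s<s_\beta$. There is $V\in C^{1,s}(\T)$, with a strictly positive equilibrium density $w\in C^s(\T)$, for which the sequence $\log(\bar Z_{n,\beta}^{\T,V}/\bar Z_{n,\beta}^{\T,0})$ is unbounded.
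\end{thm}

The change of $s_\beta$ at $\beta=4$ corresponds to the oscillating term of order $|x|^{-4/\beta}$ in the microscopic pair correlation, see \cite{Ass}. We do not decide whether $H^{1/2}$ suffices for $2<\beta<4$. At $\beta=2$, we do not claim that the condition on $w$ is optimal.

\section{Equilibrium parametrization}

In this section, $\gamma$ is a Weil--Petersson quasicircle. Our statements are invariant under dilations, so we take its length to be $2\pi$ and let $\sigma:\T\to\gamma$ be a positively oriented arc-length parametrization. We identify $\T$ with $\R/2\pi\Z$ when convenient.

Put $\psi_k=k^{-1/2}\cos k\theta$ and $\psi_{-k}=k^{-1/2}\sin k\theta$ for $k\ge1$. A real function $f=\hat f_0+\sum_kf_k\psi_k$, taken modulo constants, is identified with the sequence $(f_k)$. Its norm in $\ell^2=\ell^2(\Z_{\ne0})$ satisfies $|f|^2=2\|f\|_{1/2}^2$. Let $J$ be harmonic conjugation, so $J\psi_k=\psi_{-k}$ and $J\psi_{-k}=-\psi_k$ for $k\geq1$. Let $\Phi_M$ be the Fej\'er mean of order $M$, and let $C_hf=f\circ h$. We use three known facts.
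\begin{itemize}
\item[(W1)] The curve $\gamma$ is chord-arc, and $\sigma'$ and $\log|\phi_\pm'|$ lie in $H^{1/2}(\T)$ \cite{Bishop,TT}.
\item[(W2)] For an orientation preserving quasisymmetric homeomorphism $h$ of $\T$, the operator $C_h$ is bounded and invertible on $\ell^2$, and $C_h^*JC_h=J$ \cite{NS}.
\item[(W3)] An orientation preserving, absolutely continuous homeomorphism $h$ of $\T$ with $\log|h'|\in H^{1/2}(\T)$ is quasisymmetric, and $C_hJ-JC_h$ is Hilbert--Schmidt \cite{Shen,HS,TT}.
\end{itemize}

\subsection{Regularity and transport to the circle}

Call a positively oriented homeomorphism $z:\T\to\gamma$ \textit{admissible} if $z\#m=w_z|dz|$ with $\log w_z\in H^{1/2}(\gamma)$. The maps $h_\pm=z^{-1}\circ\phi_\pm$ then satisfy $|h_\pm'|=2\pi(w_z\circ\phi_\pm)|\phi_\pm'|$, so (W3) applies to them. Consequently $z=\phi_+\circ h_+^{-1}$ is quasisymmetric, and $f\in H^{1/2}(\gamma)$ if and only if $f\circ z\in H^{1/2}(\T)$. Moreover, $z$ is absolutely continuous with $|z'|=1/(2\pi w_z\circ z)$ almost everywhere.

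Both $\sigma$ and $\phi_-$ are admissible. Using $\sigma$, we see that $\mathcal X_\beta(\gamma)\subset H^{1/2}(\gamma)$. Under Assumption \ref{ass}, the \textit{equilibrium parametrization} of \cite{CJV,JW}, defined by $z\#m=\mu$, is therefore admissible.

For admissible $z$, define
\[
\G_z(u,v)=\log\left|\frac{u-v}{z(u)-z(v)}\right|,\qquad\G_z(u,u)=-\log|z'(u)|.
\]
Since $z^{-1}$ is H\"older continuous,
\begin{equation}\label{logbd}
|\G_z(u,v)|\le C(1+|\log|u-v||),\qquad u\ne v.
\end{equation}
Up to functions of one variable, $\G_z$ thus has an $L^2$-expansion $\sum_{k,l}(K_z)_{kl}\psi_k(u)\psi_l(v)$. For the equilibrium parametrization, the symmetric matrix $K_z$ is the operator $K_\T^{\gamma,V}$ of \cite{JW}.

From now on, $\mathbb P$ and $\E$ refer to the circular $\beta$-ensemble with points $u_j=e^{i\theta_j}$, $1\le j\le n$. Write
\[
\lambda_n=\sum_j\delta_{u_j}-nm,\qquad X(f)=\int fd\lambda_n,\qquad X=(X(\psi_k))_k,\qquad Q(\G)=\iint\G\,d\lambda_nd\lambda_n.
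\]
Theorems \ref{PF} and \ref{Sz} both concern the quantity
\[
\mathcal Z_n(V,g)=\frac{\bar Z_{n,\beta}^{\gamma,V}}{\bar Z_{n,\beta}^{\T,0}}\;\E_{n,\beta}^{\gamma,V}\Big[e^{\sum_kg(z_k)-n\int gd\mu}\Big].
\]

\begin{prop}\label{red}
Suppose that the equilibrium parametrization $z$ is admissible. Then
\begin{equation}\label{transport}
\mathcal Z_n(V,g)=\E\exp\Big(-\frac\beta2Q(\G_z)+X(f)\Big),\qquad f=\Big(g+\Big(\frac\beta2-1\Big)\log w\Big)\circ z.
\end{equation}
For fixed $n$, almost surely $Q(\G_z)=\lim_{M\to\infty}\langle X,\Phi_MK_z\Phi_MX\rangle$.
\end{prop}
\begin{proof}
By \eqref{logbd}, $U^\mu(z(u))=\int\G_z(u,v)dm(v)$ is continuous. As $\mu$ has full support, the Euler--Lagrange conditions show that $V+2U^\mu$ is constant on $\gamma$. Constants do not affect $\mathcal Z_n$, so we may take $V=-2U^\mu$, and then $I_V[\mu]=-I[\mu]=-\iint\G_z\,dm\,dm$. It follows that
\[
\sum_{j\ne k}\G_z(u_j,u_k)+n\sum_jV(z(u_j))=Q(\G_z)+\sum_j\log|z'(u_j)|+n^2I_V[\mu].
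\]
Substituting $z_j=z(u_j)$ and $|z'|=1/(2\pi w\circ z)$ gives \eqref{transport}.

Next, $\langle X,\Phi_MK_z\Phi_MX\rangle=Q(\G^M)$, where $\G^M$ is the Fej\'er mean of $\G_z$ in both variables. The terms of $Q(\G^M)$ involving $m$ converge by Fej\'er's theorem. Away from the origin, the Fej\'er kernel is $O(1/M)$. By \eqref{logbd}, only an arbitrarily small neighbourhood of $(u,v)$ therefore contributes to $\lim\G^M(u,v)$, and this limit is $\G_z(u,v)$ when $u\ne v$.

Now let $z$ be differentiable at $\theta$ with $z'(\theta)\neq0$. Then $\G_z(\theta+\frac xM,\theta+\frac yM)\to\G_z(\theta,\theta)$ for $x\ne y$. A quasisymmetric map of $\T$ distorts ratios of distances at most by powers. Using this twice, we get for $|x|,|y|\le M$
\[
\big|\G_z(\theta+\tfrac xM,\theta+\tfrac yM)-\G_z(\theta,\theta+\tfrac1M)\big|\le C(1+|\log|x-y||+|\log|x||).
\]
The rescaled Fej\'er kernel is at most $C/(1+x^2)$, so $\G^M(\theta,\theta)\to\G_z(\theta,\theta)$ by dominated convergence. Almost surely, every $\theta_j$ is such a point.
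\end{proof}

\subsection{Grunsky operator}

At our regularity, $K_z$ need not be trace class. Split a bounded operator $T$ on $\ell^2$ into the parts $T^\pm=\frac12(T\mp JTJ)$, which commute and anticommute with $J$, respectively. Let $\mathcal R$ be the space of operators with
\[
\|T\|_{\mathcal R}=\|T^+\|_{\rm tr}+\|T^-\|_{\rm HS}<\infty.
\]
A product of two Hilbert--Schmidt operators is trace class, so $\mathcal R$ is a Banach algebra up to equivalence of norms. Also, $\Phi_MT\Phi_M\to T$ in $\mathcal R$. In terms of the Carleman determinant, put
\[
\Det(I+T)={\det}_2(I+T)\,e^{\tr T^+},\qquad T\in\mathcal R.
\]
This is continuous on $\mathcal R$. For trace class $T$ it is the Fredholm determinant, since then $\tr T^-=0$. By density, it is multiplicative. Identity \eqref{dirichlet} below extends one found for smooth data in \cite{CJ,JW}.

\begin{prop}\label{K}
Let $z$ be admissible. Then $K_z\in\mathcal R$, and $K_z\ge-\kappa I$ for some $\kappa\in(0,1)$. Moreover,
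\begin{gather}
\langle f,(I+K_z)^{-1}f\rangle=2\Dir(f\circ z^{-1}),\qquad f\in\ell^2,\label{dirichlet}\\
\Det(I+K_z)=e^{-I^L(\gamma)/12}.\label{det}
\end{gather}
If $\gamma=\T$, then also $2K_z^+=K_z^2(I+K_z)^{-1}$.
\end{prop}
\begin{proof}
Let $A_z=\frac12(C_{h_+}^*C_{h_+}+C_{h_-}^*C_{h_-})$. This operator is bounded, positive and invertible, and $\langle f,A_zf\rangle=2\Dir(f\circ z^{-1})$.

Take trigonometric polynomials $a$ and $f$ of mean zero. Put $\nu=z\#(a\,m)$ and $\vec a=(\int a\psi_kdm)_k$. The potential $U^\nu$ is continuous on the sphere, harmonic off $\gamma$ and of finite Dirichlet integral. The coefficient sequence of $U^\nu\circ z$ is $(I+K_z)\vec a$. The extension $F=(f\circ z^{-1})_{\rm ext}$ is continuous and has finite energy off $\gamma$. Almost every horizontal or vertical line meets $\gamma$ in a finite set, so $F\in W^{1,2}_{\rm loc}(\C)$. Testing $-\Delta U^\nu=2\pi\nu$ against $F$ gives
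\[
\langle f,A_z(I+K_z)\vec a\rangle=\frac1{2\pi}\int_\C\nabla F\cdot\nabla U^\nu\,dxdy=\int Fd\nu=\langle f,\vec a\rangle.
\]
Hence $I+K_z=A_z^{-1}$, which proves \eqref{dirichlet} and the lower bound.

For $C=C_{h_\pm}$, the identity $C^*JC=J$ reads $C^*(C^+-C^-)=I$. Thus
\[
C^*C-I=2(C^+)^*C^-+2(C^-)^*C^-.
\]
By (W3), the first term is Hilbert--Schmidt and anticommutes with $J$, and the second is trace class. So $A_z-I\in\mathcal R$, and $K_z=-(A_z-I)+(A_z-I)^2A_z^{-1}\in\mathcal R$.

It also follows from (W2) that
\begin{equation}\label{sympl}
J^{-1}(C^*C)J=(C^*C)^{-1}.
\end{equation}
In the polar decomposition $C=Oe^H$, the Hilbert--Schmidt operator $H=\frac12\log C^*C$ therefore anticommutes with $J$, and the orthogonal operator $O$ commutes with $J$. Conjugation by $O$ preserves $\Det$. Since $\tr\Phi_MH\Phi_M=0$, we have $\Det e^H=1$. Now take $C=C_{h_-}$. Comparing quadratic forms gives
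\[
A_z=C^*A_{\phi_-}C=e^HO^*A_{\phi_-}Oe^H,
\]
so $\Det(I+K_z)=\Det(I+K_{\phi_-})$.

The map $\phi_-$ has a quasiconformal extension, so \eqref{logbd} holds uniformly on circles of radius close to $1$. We may thus pass to the boundary in the real part of \eqref{grunsky}, which gives
\begin{equation}\label{K0}
K_{\phi_-}=\begin{pmatrix}\re B&\im B\\ \im B&-\re B\end{pmatrix}.
\end{equation}
This operator anticommutes with $J$, and its eigenvalues are plus and minus the singular values of $B$. Hence $\Det(I+K_{\phi_-})=\det(I-BB^*)$, which is \eqref{det}.

If $\gamma=\T$, then $A_z=C^*C$, and \eqref{sympl} gives $2K_z^+=K_z+(I+K_z)^{-1}-I=K_z^2(I+K_z)^{-1}$.
\end{proof}

\subsection{The arc-length parametrization}

For $\beta>2$, we will use that $\G_\sigma$ is better behaved than a general $\G_z$. Let $\A$ be the space of absolutely continuous functions on $\T$ with
\[
\|f\|_\A=\|f\|_\infty+\int_0^{2\pi}|f'|\,d\theta+\|f\|_{1/2}<\infty.
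\]
Fej\'er means are contractions of $\A$ and converge in it. Let $\A\pt\A$ consist of the functions $\sum_ia_i(x)b_i(y)$ with $\sum_i\|a_i\|_\A\|b_i\|_\A<\infty$, normed by the infimum of these sums. The next proof is a square function estimate, in the spirit of the $\beta$-number description of Weil--Petersson curves in \cite{Bishop}.

\begin{prop}\label{nuclear}
We have $\G_\sigma\in\A\pt\A$, where $\G_\sigma=0$ on the diagonal.
\end{prop}
\begin{proof}
Choose $\chi_1\in C_c^\infty(\R)$ and $\chi_2\in C_c^\infty(\R\setminus\{0\})$ with $\sum_k\chi_1(x-2\pi k)=1$ and $\sum_{j\in\Z}\chi_2(2^jt)=1$ for $t\ne0$. The function $\chi(x,y)=\chi_1(x)\chi_2(x-y)$ is supported in $\Omega^2$ for some bounded open interval $\Omega$. For $j\ge j_0$ and $0\le k<2^j$, consider the arc $E=2^{-j}(\Omega+2\pi k)$ and the function $\chi_E(x,y)=\chi(2^jx-2\pi k,2^jy-2\pi k)$ on $\T^2$. Off the diagonal, $\sum_E\chi_E$ agrees with a smooth function $\chi_*$ that equals $1$ near the diagonal. We have
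\[
\G_\sigma=(1-\chi_*)\G_\sigma+\chi_*\log\left|\frac{e^{ix}-e^{iy}}{x-y}\right|-\sum_E\chi_E\log\left|\frac{\sigma(x)-\sigma(y)}{x-y}\right|.
\]
The first two terms are smooth functions of $(x,y,\sigma(x),\sigma(y))$. Expanding in a Fourier series in these variables, and using that $\sigma$ is Lipschitz, we see that they lie in $\A\pt\A$.

Let $\tau_E\in\T$ be a point nearest to the mean of $\sigma'$ over $E$, and let $\delta_E^4$ be the mean of $|\sigma'-\tau_E|^4$ over $E$. Since $|\sigma'|=1$, the number $\delta_E$ is at most twice the mean $L^4$-oscillation of $\sigma'$ on $E$. The embedding $H^{1/4}\subset L^4$ gives
\[
\delta_E^2\le C|E|^{-1/2}\iint_{E^2}\frac{|\sigma'(x)-\sigma'(y)|^2}{|x-y|^{3/2}}dxdy.
\]
As $\sum_{E\ni x,y}|E|^{-1/2}\le C|x-y|^{-1/2}$, it follows that $\sum_E\delta_E^2\le C\|\sigma'\|_{1/2}^2<\infty$. In particular, all $\delta_E$ are small if $j_0$ is large.

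It remains to bound the term indexed by $E$ by $C\delta_E^2$. Define $q$ on $\Omega$ by $q(0)=0$ and $q'(x)=\bar\tau_E\,\sigma'(2^{-j}(x+2\pi k))-1$. Since $|1+q'|=1$, we have $\re q'=-\frac12|q'|^2$. Hence $\|q\|_{H^1}\le C\delta_E$ and $\|\re q\|_{H^1}\le C\delta_E^2$.

Fix a real smooth cutoff $\tilde\chi$ that equals $1$ on the support of $\chi$ and vanishes near the diagonal, and put
\[
v(x,y)=\frac{\tilde\chi(x,y)}{x-y}\,(q(x)-q(y)).
\]
In the Banach algebra $H^1(\Omega)\pt H^1(\Omega)$, we have $\|v\|\le C\delta_E$ and $\|\re v\|\le C\delta_E^2$. The power series of the logarithm gives $\|\chi\log|1+v|\,\|\le C\delta_E^2$, and $\chi\log|1+v|$ is the rescaled term indexed by $E$. After inserting a cutoff in each variable, its factors are compactly supported in $\Omega$. For such a factor $a$, we have $\|a(2^j\cdot-2\pi k)\|_\A\le C\|a\|_{H^1}$ uniformly in $j$ and $k$, because $\|f\|_{1/2}^2\le\|f\|_2\|f'\|_2$.
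\end{proof}

\section{Proofs of the main results}

\subsection{Strategy}

We compare the exponent in \eqref{transport} with its Fej\'er truncations in the Orlicz norm
\[
\en Y=\inf\{t>0:\E e^{|Y|/t}\le2\}.
\]
Let $K\in\mathcal R$ be symmetric and $f\in\ell^2$. We say that a sequence of random variables $\Theta_n$ has \textit{type} $(K,f)$ if
\[
\lim_{M\to\infty}\limsup_{n\to\infty}\en{\Theta_n-\Theta_{n,M}}=0,\qquad\Theta_{n,M}=-\frac\beta2\langle X,\Phi_MK\Phi_MX\rangle+X(\Phi_Mf).
\]
Types are additive, and Proposition \ref{crit} computes $\lim\E e^{\Theta_n}$ from the type.

For $\beta\le2$, Jack polynomials give Gaussian bounds at all frequencies, and this suffices. For $\beta>2$, they give uniform bounds only up to frequency $n/\log n$. We then smooth the equilibrium density, which leaves a uniformly small linear statistic. It is controlled by the following result, proved in Section \ref{S_key}.

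\begin{thm}\label{key}
Let $\beta>0$ and $s>s_\beta$. Then $\en{X(f)}\to0$ as $n\to\infty$, uniformly over all Borel functions $f:\T\to\R$ with $\sup|f|\le n^{-s}$.
\end{thm}

Below, constants may depend on $\beta$ and on fixed exponents, but not on $n$.

\subsection{Gaussian bounds}

Put $\alpha=2/\beta$ and $p_k=\sum_ju_j^k$. Let $\zeta_k$ be independent, rotation invariant complex Gaussians with $\E|\zeta_k|^2=\alpha k$. Regard symmetric functions as polynomials in the power sums. The Jack scalar product is then $\langle F,G\rangle_\alpha=\E F(\zeta)\overline{G(\zeta)}$, and the Jack functions $P_\lambda$ form an orthogonal basis, homogeneous of degree $|\lambda|$. By \cite[VI.10]{Mac}, see also \cite{JM},
\begin{equation}\label{jack}
\E P_\lambda(u)\overline{P_\nu(u)}=\delta_{\lambda\nu}\|P_\lambda\|_\alpha^2\,\mathcal N_\lambda(n),\qquad\mathcal N_\lambda(n)=\prod_{(i,j)\in\lambda}\Big(1+\frac{1-\alpha}{n-i+j\alpha}\Big),
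\end{equation}
where $\mathcal N_\lambda(n)$ is read as $0$ if $\lambda$ has more than $n$ rows. Since $\mathcal N_\lambda(n)\to1$, any finitely many coordinates of $X$ converge in law to independent $\mathcal N(0,1/\beta)$ variables \cite{JM}.

Let $\varrho=1$ if $\beta\le2$, and $\varrho=\exp((1+\frac\beta2+\log n)/(2n))$ if $\beta>2$. Let $R$ be the diagonal matrix with entries $\varrho^{|k|}$. For $\beta\le2$, part (i) of the next result is due to Gorbunov \cite{Gor}, whose argument we follow.

\begin{prop}\label{gauss}
Let $f$ and the symmetric matrix $T$ be supported on indices $|k|\le N$.
\begin{itemize}
\item[(i)] $\E e^{X(f)}\le\exp(|Rf|^2/(2\beta))$.
\item[(ii)] If $T\ge0$ or $T=T^-$, and $\|RTR\|<1$, then $\E e^{\frac\beta2\langle X,TX\rangle}\le\det(I-RTR)^{-1/2}$.
\item[(iii)] $\en{X(f)}\le C\varrho^N|f|$ and $\en{\langle X,TX\rangle}\le C\varrho^{2N}\|T\|_{\mathcal R}$, with $C=C(\beta)$.
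\end{itemize}
\end{prop}
\begin{proof}
We claim that $\mathcal N_\lambda(n)\le\varrho^{2|\lambda|}$. This is clear for $\alpha\ge1$. For $\alpha<1$, a column of length $l\le n$ contributes to $\log\mathcal N_\lambda(n)$ at most
\[
\sum_{i\le l}\frac1{n-i+\alpha}\le\frac ln\sum_{i\le n}\frac1{n-i+\alpha}\le2l\log\varrho.
\]
Hence $\E|F(p_1,\dots,p_N)|^2\le\E|F(\varrho\zeta_1,\dots,\varrho^N\zeta_N)|^2$ for polynomials $F$. By Fatou's lemma for the Taylor polynomials, the same holds for entire $F$.

Now $X(f)$ is the real part of a linear form in the $p_k$. If $T=T^-$, then $\langle X,TX\rangle$ changes sign under $p\mapsto ip$, so it is the real part of a holomorphic quadratic form. Gaussian integration gives (i), and (ii) for $T=T^-$. For $T\ge0$, apply (i) to $f=\sqrt{\beta T}\,\xi$ and average over a standard Gaussian vector $\xi$; this linearization also appears in \cite{J22}.

For (iii), split $T$ into $T^-$ and the positive and negative parts of $T^+$. Apply (i) and (ii) to small multiples, and use $\det(I-S)^{-1}\le\exp(\tr S+\|S\|_{\rm HS}^2)$ for symmetric $S$ with $\|S\|\le\frac12$, together with $\tr RT^-R=0$.
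\end{proof}

\begin{prop}\label{crit}
If $\Theta_n$ has type $(K,f)$ and $K\ge-\kappa I$ with $\kappa\in(0,1)$, then
\[
\lim_{n\to\infty}\log\E e^{\Theta_n}=\Lambda(K,f):=-\frac12\log\Det(I+K)+\frac1{2\beta}\langle f,(I+K)^{-1}f\rangle.
\]
\end{prop}
\begin{proof}
Fix $M$. We have $\Theta_{n,M}\le\frac\beta2\kappa|\Phi_MX|^2+X(\Phi_Mf)$ and $\varrho\to1$. By Proposition \ref{gauss} and H\"older's inequality, $\E e^{p\Theta_{n,M}}$ is bounded in $n$ for each $1\le p<1/\kappa$. Convergence in law and uniform integrability give, for these $p$,
\[
\lim_{n\to\infty}\log\E e^{p\Theta_{n,M}}=\Lambda(p\Phi_MK\Phi_M,p\Phi_Mf).
\]
The right side tends to $\Lambda(pK,pf)$ as $M\to\infty$. Fix $p\in(1,1/\kappa)$ with conjugate exponent $p'$. Then
\[
|\E e^{\Theta_n}-\E e^{\Theta_{n,M}}|\le\|e^{\Theta_{n,M}}\|_p\,\|e^{\Theta_n-\Theta_{n,M}}-1\|_{p'},
\]
and the last factor tends to zero with $\en{\Theta_n-\Theta_{n,M}}$.
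\end{proof}

We also need the model of Killip and Nenciu \cite{KN}. Let $a_0,a_1,\dots$ be independent and rotation invariant, with $|a_0|=1$ and $\mathbb P(|a_j|^2>t)=(1-t)^{\beta j/2}$ for $j\ge1$. Define Blaschke products $b_j$ of degree $j$ by
\[
b_1(u)=a_0u,\qquad b_{j+1}(u)=u\,\frac{a_j+b_j(u)}{1+\bar a_jb_j(u)},
\]
and let $\mathcal F_j=\sigma(a_0,\dots,a_{j-1})$. Their theorem, written in terms of the Schur algorithm by Geronimus' theorem \cite{Simon}, states that
\begin{equation}\label{KN}
F(u):=\frac{1+b_n(u)}{1-b_n(u)}=\sum_{j=1}^n\omega_j\frac{u_j+u}{u_j-u}.
\end{equation}
Here $(u_j)$ is the circular $\beta$-ensemble, and $(\omega_j)$ is an independent Dirichlet$(\frac\beta2,\dots,\frac\beta2)$ vector. Martingales built from the phase of $b_j$ are a standard tool, see \cite{KS,CN}.

\begin{prop}\label{BV}
For every $\beta>0$, we have $\en{X(f)}\le C\|f\|_\A$ and $\en{Q(\G)}\le C\|\G\|_{\A\pt\A}$.
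\end{prop}
\begin{proof}
It suffices to prove $\en{X(f)^2}\le C\|f\|_\A^2$ for real trigonometric polynomials $f$. For $\eta\in\T$, let
\[
X_j^\eta=\sum_{b_j(u)=\eta}f(u)-j\hat f_0,\qquad Y_j=\int X_j^\eta\,dm(\eta)=\int f\,(|b_j'|-j)\,dm.
\]
Since $\bar\eta b_j$ has the law of $b_j$, each $X_j^\eta$ has the law of $X(f)$ for $j$ points. The level sets of $b_n$ interlace, so $|X(f)-Y_n|\le\int|f'|d\theta$. On $\T$,
\[
|b_{j+1}'|=1+\frac{1-|a_j|^2}{|1+\bar a_jb_j|^2}\,|b_j'|.
\]
The Poisson kernel has mean $1$, so $(Y_j)$ is a martingale. By Jensen's inequality and Proposition \ref{gauss}(i),
\[
\E e^{tY_n}\le\liminf_{j\to\infty}\E e^{tY_j}\le\liminf_{j\to\infty}\E e^{tX_j^1}\le e^{t^2|f|^2/(2\beta)},\qquad t\in\R.
\]
Thus $X(f)$ is a sub-Gaussian variable plus a bounded one, with the required norms.
\end{proof}

\subsection{Proof of Theorem \ref{key}}\label{S_key}

\subsubsection{Powers of the Blaschke product}

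The exponent $s_\beta$ enters through the following estimate.

\begin{prop}\label{harm}
For $k\ge1$, $n\ge2$ and real $f$ with $|f|\le1$,
\[
\Big\|\int f\,b_n^k\,dm\Big\|_{\exp}\le Ck^2n^{s_\beta-1}\log n.
\]
\end{prop}
\begin{proof}
Put $\vartheta=1-s_\beta=\min\{\frac12,\alpha\}$. On $\T$, we have $b_{j+1}=ub_je_j$, where $e_j=(1+a_j\bar b_j)/(1+\bar a_jb_j)$ is unimodular. Uniformly in $k$ and $a_j$,
\begin{equation}\label{taylor}
e_j^k=1+O(k|a_j|),\qquad e_j^k=1+k(a_j\bar b_j-\bar a_jb_j)+O(k^2|a_j|^2).
\end{equation}
Let $\nu=\beta j/2$. In polar coordinates centred at $-1$, one finds that $\arg(1+a_j)$ has density proportional to $\cos^{2\nu}t$ on $(-\frac\pi2,\frac\pi2)$. Hence
\[
\pi_j:=\E[e_j^k\mid\mathcal F_j]=\prod_{i=1}^k\frac{\nu+1-i}{\nu+i},\qquad|\pi_j|\le\frac j{j+\alpha}.
\]
By \eqref{taylor}, also $|\pi_j-1|\le Ck^2/j$. The products $\Pi_j=\pi_j\cdots\pi_{n-1}$ satisfy $|\Pi_j|\le C(j/n)^\vartheta$.

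Consider the martingale
\[
M_j=\E\Big[\int fb_n^k\,dm\,\Big|\,\mathcal F_j\Big]=\Pi_j\int fu^{k(n-j)}b_j^k\,dm.
\]
We have $|M_1|\le Cn^{-\vartheta}$. By \eqref{taylor}, $M_{j+1}-M_j=d_j+d_j'$, where both terms are martingale differences and
\begin{gather*}
d_j=k\Pi_{j+1}(a_jY_j^--\bar a_jY_j^+),\qquad Y_j^\pm=\int fu^{k(n-j)}b_j^{k\pm1}dm,\\
|d_j'|\le Ck^2n^{-\vartheta}j^{-1/2}(1+j|a_j|^2).
\end{gather*}
We estimate real parts; imaginary parts are treated in the same way.

Since $\mathbb P(j|a_j|^2>t)\le e^{-\beta t/2}$, for $|t|\le cn^\vartheta/k^2$ we have
\[
\E[e^{t\re d_j'}\mid\mathcal F_j]\le\exp(Ct^2k^4n^{-2\vartheta}/j).
\]
Multiplying these bounds gives the required estimate for $\sum_jd_j'$.

Similarly, $\E[e^{t\re d_j}\mid\mathcal F_j]\le\exp(Ct^2k^2n^{-2\vartheta}y_j)$ for all real $t$, where $y_j=|Y_j^+|^2+|Y_j^-|^2$. Here we used $|\Pi_{j+1}|^2/j\le Cn^{-2\vartheta}$. The exponential supermartingale and the Cauchy--Schwarz inequality give
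\begin{equation}\label{supermart}
\E e^{t\sum_j\re d_j}\le\Big(\E\exp\Big(Ct^2k^2n^{-2\vartheta}\sum_jy_j\Big)\Big)^{1/2}.
\end{equation}
To bound $\sum_jy_j$, put $c_j=u^{-j}b_j$, so that $c_{j+1}=c_je_j$. For $j\ge i$,
\begin{gather*}
\E[|Y_j^\pm|^2\mid\mathcal F_i]=\iint f(u)f(v)(u\bar v)^{kn\pm j}\,r_j(u,v)\,dm(u)dm(v),\\
r_j(u,v)=\E\big[(c_j(u)\overline{c_j(v)})^{k\pm1}\mid\mathcal F_i\big].
\end{gather*}
We have $|r_j|\le1$. The linear terms in \eqref{taylor} have conditional mean zero, so $|r_{j+1}-r_j|\le Ck^2/j$. Summation by parts yields
\[
\Big|\sum_{j=i}^{n-1}(u\bar v)^{\pm j}r_j(u,v)\Big|\le C\min\Big\{n,\frac{k^2\log n}{|u-v|}\Big\}.
\]
Therefore $\E[\sum_{j\ge i}y_j\mid\mathcal F_i]\le y_*:=Ck^2\log^2n$ for every $i$. Ordering the indices and conditioning successively, we get $\E(\sum_jy_j)^p\le p!\,y_*^p$ for all integers $p\geq1$. Thus $\E\exp(\sum_jy_j/(2y_*))\le2$. The right side of \eqref{supermart} is then at most $\sqrt2$ for $|t|\le cn^\vartheta/(k^2\log n)$, which completes the proof.
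\end{proof}

\subsubsection{The tilted gas}

Since $s$ may be decreased, it suffices to prove $\log\E e^{X(f)}\to0$ uniformly, for $s_\beta<s<1$, $|f|\le n^{-s}$ and $\hat f_0=0$. Define
\[
d\Q=\frac{e^{X(f)}}{\E e^{X(f)}}\,d\mathbb P,\qquad D=\E_\Q X(f)=n\int f\rho\,dm,
\]
where $\rho$ is the density of $\theta_1$ under $\Q$ with respect to $m$. The weights $\omega_j$ keep their law under $\Q$ and remain independent of the points.

The number $D\le n^{1-s}$ is the sum of $\log\E e^{X(f)}\ge0$ and the relative entropy of $\Q$. It is therefore enough to show that $D\to0$. The entropy inequality gives, for every random variable $Y\geq0$,
\begin{equation}\label{entropy}
\E_\Q Y\le D+\log\E e^Y.
\end{equation}
Throughout, $n$ is large and
\[
\eps=\frac{s-s_\beta}{100},\qquad N=\lfloor n^{1-\eps}\rfloor,\qquad\ell=\frac nN,\qquad L=\lceil n\ell^4\rceil,\qquad r=1-\frac1N.
\]
We measure crowding and depletion near $e^{ix}$ by
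\[
\Xi_1(x)=\frac1n\sum_j\frac1{|u_j-re^{ix}|},\qquad\Xi_2(x)=\frac1n\sum_j\frac{1-r^2}{|u_j-re^{ix}|^2}.
\]
A term of $\Xi_1$ changes by at most a factor $2$ when $\theta_j-x$ changes by at most $1/N$.

\begin{prop}\label{local}
We have
\[
\E_\Q\int\big(\Xi_1\mathbf 1_{\Xi_1>\ell}+\mathbf 1_{\Xi_2<1/2}\big)dm\le Cn^{-s},\qquad\Q(\Xi_1(\theta_1)>2\ell)\le Cn^{-s}.
\]
\end{prop}
\begin{proof}
Let $\varphi(\theta)$ be either $|e^{i\theta}-r|^{-1}$ or $-(1-r^2)|e^{i\theta}-r|^{-2}$. In the first case, multiplying the binomial series of $(1-re^{\pm i\theta})^{-1/2}$ gives $\hat\varphi_0=O(\log n)$ and $|\hat\varphi_k|\le(N/|k|)^{1/2}r^{|k|}$. In the second case, $\hat\varphi_k=-r^{|k|}$. In both cases $|k||\hat\varphi_k|^2\le Ne^{-|k|/N}$.

Put $\xi(y)=\frac1nX(\varphi(\cdot-y))$. Let $S$ be a subset of a grid of $N$ equally spaced points, and let $\hat S_k=\sum_{y\in S}e^{-iky}$. The sum of $|\hat S_k|^2$ over $N$ consecutive integers is $N|S|$. Proposition \ref{gauss}(i) extends to smooth functions by Fatou's lemma, and $\varrho^2\le e^{1/(2N)}$. Hence
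\[
\log\E\exp\Big(\ell\sum_{y\in S}\xi(y)\Big)\le\frac CN\sum_ke^{-|k|/(2N)}|\hat S_k|^2\le C|S|.
\]
Using $e^{t_+}\le1+e^t$ and expanding the product over the grid, we obtain
\[
\E\exp\Big(\ell\sum_y(\xi(y)-\tfrac14)_+\Big)\le(1+e^{C-\ell/4})^N\le2.
\]
Apply \eqref{entropy} and average over rotations of the grid. This gives $\E_\Q\int(\xi-\frac14)_+dm\le(D+1)/n\le2n^{-s}$, and the first estimate follows.

If $\Xi_1(\theta_j)>2\ell$, then for $|x-\theta_j|\le1/N$ we have $\Xi_1(x)>\ell$ and $|u_j-re^{ix}|^{-1}\ge N/2$. Thus
\[
\int\Xi_1\mathbf 1_{\Xi_1>\ell}\,dm\ge\frac{\#\{j:\Xi_1(\theta_j)>2\ell\}}{2\pi n},
\]
and the second estimate follows by exchangeability.
\end{proof}

Let $\mathcal V_L$ be the de la Vall\'ee Poussin mean. It reproduces trigonometric polynomials of degree at most $L$, its values have degree less than $2L$, and it has norm at most $3$ on $L^1$ and $L^\infty$. We remove the high frequencies of $\rho$ by a local form of the change of variables in \cite{J88}.

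\begin{prop}\label{smooth}
We have $\|\rho-\mathcal V_L\rho\|_{L^1}\le C\ell^2n^{-s}$.
\end{prop}
\begin{proof}
Fix a smooth $\chi:\R\to[0,1]$, supported in $[-1,1]$, with $\chi(0)=1$. Given $x$, let $v(y)=\chi(N(y-x))$, extended periodically, and let $T_t(y)=y+tv(y)$. For real $|t|\le\delta:=1/(n\ell^3)$, this is a diffeomorphism of $\T$ that sends $x$ to $x+t$.

Let $p$ be the joint density of the points under $\Q$, and put $\theta_1=x$. Substituting $\theta_j\mapsto T_t\theta_j$ for $j\geq2$ gives
\begin{equation}\label{shift}
\rho(x+t)=\int p(\theta)\,e^{W(t)+\sum_j(f(T_t\theta_j)-f(\theta_j))}\,dm(\theta_2)\cdots dm(\theta_n),
\end{equation}
where
\[
W(t)=\beta\sum_{j<k}\log\frac{\sin\frac12(T_t\theta_j-T_t\theta_k)}{\sin\frac12(\theta_j-\theta_k)}+\sum_{j\ge2}\log(1+tv'(\theta_j)).
\]
If $\Xi_1(x)>4\ell$, then the moved configuration satisfies $\Xi_1(x+t)>2\ell$. By Proposition \ref{local}, this part of \eqref{shift} has norm at most $Cn^{-s}$ in $L^1(dm(x))$.

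Suppose now that $\Xi_1(x)\le4\ell$. At most $8\ell^2$ points lie within distance $1/N$ of $x$, and only these move. The sum involving $f$ is therefore $O(\ell^2n^{-s})$. For such a point $\theta_j$ and any $k\neq j$,
\[
\frac{|v(\theta_j)-v(\theta_k)|}{|u_j-u_k|}\le C\min\Big\{N,\frac1{|u_j-u_k|}\Big\}\le\frac C{|u_k-re^{ix}|}.
\]
Hence $W$ is analytic in the complex disc $|t|\le\delta$, and there $|W(t)|\le C|t|\ell^2n\,\Xi_1(x)\le C$.

We conclude that $\rho(x+t)=\rho_0(x,t)+\rho_1(x,t)$ for real $|t|\leq\delta$, where
\[
\rho_0(x,t)=\int_{\Xi_1(x)\le4\ell}p\,e^{W(t)},\qquad\|\rho_1(\cdot,t)\|_{L^1}\le C\ell^2n^{-s}.
\]
The function $\rho_0(x,\cdot)$ is analytic and bounded by $C\rho(x)$ in the disc. Fix an integer $q\ge1/\eps$. By Cauchy's estimates, the $q$-th difference of $\rho$ with step $|t|\le1/L\leq\delta/\ell$ satisfies
\[
\|\Delta_t^q\rho\|_{L^1}\le C(\ell^{-q}+\ell^2n^{-s})\le C\ell^2n^{-s}.
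\]
By the Jackson--Stechkin theorem \cite[Ch.~7]{DL}, the $L^1$-distance from $\rho$ to the trigonometric polynomials of degree $L$ is at most $C_q\sup_{|t|\le1/L}\|\Delta_t^q\rho\|_{L^1}$. The claim follows.
\end{proof}

Next we show that only small powers of $b_n$ matter. Put $f_0=\mathcal V_Lf$ and $k_0=\lceil\ell^{20}\rceil$.

\begin{prop}\label{trunc}
We have
\[
\int f_0\rho\,dm=2\re\sum_{k=1}^{k_0}\E_\Q\int f_0b_n^k\,dm+O(\ell^7n^{-s}).
\]
\end{prop}
\begin{proof}
Let $r_1=1-1/L$, and let $f_1$ be obtained from $f_0$ by the Fourier multiplier $r_1^{-|k|}$. By the Bernstein--Szeg\H o inequality, the multiplier $|k|$ has norm at most $2L$ on trigonometric polynomials of degree $2L$ in the uniform norm. Exponentiating gives $\|f_1\|_\infty\le Cn^{-s}$.

Since $\E\omega_j=1/n$, formula \eqref{KN} gives
\[
\int f_0\rho\,dm=\E_\Q\sum_j\omega_jf_0(u_j)=\E_\Q\int f_1(u)\re F(r_1u)\,dm(u).
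\]
Insert $F=1+2\sum_{k\le k_0}b_n^k+(1+F)b_n^{k_0+1}$, and note that $\int f_1(u)b_n(r_1u)^kdm=\int f_0b_n^kdm$. It remains to prove
\begin{equation}\label{tail}
\E_\Q\int|1+F(r_1u)|\,|b_n(r_1u)|^{k_0}\,dm(u)\le C\ell^7n^{-s}.
\end{equation}

Fix $u=e^{ix}$ and condition on the points. Write $\omega_j=\Gamma_j/\sum_i\Gamma_i$, with independent Gamma$(\beta/2)$ variables $\Gamma_j$. Outside an event of probability $Cne^{-c\ell}$, we have $\max_j\omega_j\le\ell/n$ and $\sum_i\Gamma_i\le\beta n$. Let $t_j=(1-r^2)/|u_j-ru|^2\le2N$. If $\Xi_2(x)\ge\frac12$, then
\[
\E\exp\Big(-\sum_j\frac{\Gamma_jt_j}{2N}\Big)=\prod_j\Big(1+\frac{t_j}{2N}\Big)^{-\beta/2}\le e^{-\beta\ell/16}.
\]
In that case $\sum_j\Gamma_jt_j\ge\beta n/16$, and so $\re F(ru)\ge1/16$, outside a further event of probability $e^{-\beta\ell/32}$. The exceptional events are negligible in \eqref{tail}, since always $|1+F(r_1u)|\le2L$.

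We have $\frac NL|u_j-ru|\le|u_j-r_1u|\le2|u_j-ru|$ and $L/N\le2\ell^5$. Off the exceptional events, therefore,
\[
|1+F(r_1u)|\le C\ell^6\,\Xi_1(x),\qquad\re F(r_1u)\ge c\,\ell^{-5}\,\mathbf 1_{\Xi_2(x)\ge1/2}.
\]
If $\Xi_1(x)\le\ell$ and $\Xi_2(x)\ge\frac12$, then at $r_1u$ we get $1-|b_n|^2=4\re F/|1+F|^2\ge c\ell^{-19}$, so that $|b_n|^{k_0}\le e^{-c\ell}$. Otherwise, the integrand in \eqref{tail} is at most $C\ell^7(\Xi_1\mathbf 1_{\Xi_1>\ell}+\mathbf 1_{\Xi_2<1/2})$. Proposition \ref{local} now gives \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By Proposition \ref{smooth}, $D=n\int f_0\rho\,dm+O(\ell^2n^{1-2s})$. By \eqref{entropy}, $\E_\Q|Y|\le(D+1)\en Y$. Propositions \ref{trunc} and \ref{harm} thus give
\[
D\le C\ell^7n^{1-2s}+C\ell^{60}n^{s_\beta-s}\log n\,(D+1).
\]
Both coefficients tend to zero by the choice of $\eps$. Hence $D\to0$, uniformly in $f$.
\end{proof}

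\subsection{Proof of Theorems \ref{PF} \& \ref{Sz}}

Let $z$ and $f$ be as in \eqref{transport}. We will prove that
\begin{equation}\label{goal}
\lim_{n\to\infty}\log\mathcal Z_n(V,g)=\Lambda(K_z,f)=\frac{I^L(\gamma)}{24}+\frac1\beta\Dir\Big(g+\Big(\frac\beta2-1\Big)\log w\Big).
\end{equation}
The second equality is Proposition \ref{K}. The case $g=0$ is Theorem \ref{PF}, and subtracting it gives Theorem \ref{Sz}.

\begin{proof}[Proof of \eqref{goal} for $\beta\le2$]
Let $\Theta_n$ be the exponent in \eqref{transport}. By Proposition \ref{red} and the Fej\'er--Lebesgue theorem, $\Theta_{n,M'}\to\Theta_n$ almost surely as $M'\to\infty$. Apply Proposition \ref{gauss}(iii), where now $\varrho=1$, to $\Theta_{n,M'}-\Theta_{n,M}$. Fatou's lemma gives
\[
\en{\Theta_n-\Theta_{n,M}}\le C\|K_z-\Phi_MK_z\Phi_M\|_{\mathcal R}+C|f-\Phi_Mf|.
\]
So $\Theta_n$ has type $(K_z,f)$, and Proposition \ref{crit} applies.
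\end{proof}

\begin{proof}[Proof of \eqref{goal} for $\beta>2$]
Let $g,\log w\in C^s(\gamma)$ with $s_\beta<s'<s<1$. Choose $\eps>0$ so small that $N=\lfloor n^{1-\eps}\rfloor$ satisfies
\begin{equation}\label{choice}
nN^{-1-s}\log N=o(n^{-s'}).
\end{equation}
Then also $N^{-s}=o(n^{-s'})$, $nN^{-2s}\to0$ and $n^2N^{-1-2s}\log N\to0$.

\textit{Step 1: smoothing the density.} Write $z=\sigma\circ h$. Since $(h^{-1})'=2\pi w\circ\sigma$, the lift of $h$ is a $C^{1,s}$ diffeomorphism. Put $h_n={\rm id}+\mathcal V_N(h-{\rm id})$. By Jackson's theorem,
\[
\|h_n-h\|_\infty\le CN^{-1-s},\qquad\|h_n'-h'\|_\infty\le CN^{-s},\qquad\|h_n'\|_{C^s}\le C.
\]
For large $n$, the map $z_n=\sigma\circ h_n$ is admissible. It is the equilibrium parametrization for $V_n=-2U^{\mu_n}$, where $\mu_n=z_n\#m=w_n|dz|$. In the arc-length coordinate, $\mu-\mu_n=d'\,m$ with $d=h^{-1}-h_n^{-1}$, and
\[
\|d\|_\infty\le CN^{-1-s},\qquad\|d'\|_\infty\le CN^{-s}.
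\]
We have
\[
U^{\mu-\mu_n}(\sigma(x))=\int\big(\G_\sigma(x,y)-\log|e^{ix}-e^{iy}|\big)\,d'(y)\,dm(y).
\]
Integrate by parts. The first term is $O(\|d\|_\infty)$ by Proposition \ref{nuclear}, and the second is at most $C\int|d(y)-d(x)|/|e^{ix}-e^{iy}|\,dy$ in modulus. Hence
\begin{equation}\label{pot}
\sup_\gamma|U^{\mu-\mu_n}|\le CN^{-1-s}\log N,\qquad|I[\mu-\mu_n]|\le CN^{-1-2s}\log N.
\end{equation}
For $a\in C^s(\T)$, we have $\|a-\mathcal V_Na\|_\infty\le CN^{-s}$ and $\|(\mathcal V_Na)'\|_\infty\le CN^{1-s}$. Therefore
\begin{equation}\label{pair}
\int a\,d'\,dm=O(N^{-2s}).
\end{equation}

Take $V=-2U^\mu$ as before, and put $g_n=g+\beta nU^{\mu-\mu_n}$. Then $g-\frac\beta2nV=g_n-\frac\beta2nV_n$, so $\mathcal Z_n(V,g)$ and $\mathcal Z_n(V_n,g_n)$ differ only in their normalizations:
\[
\log\frac{\mathcal Z_n(V,g)}{\mathcal Z_n(V_n,g_n)}=-\frac\beta2n^2I[\mu-\mu_n]+\Big(1-\frac\beta2\Big)n\big(S[\mu]-S[\mu_n]\big)-n\int g\,d(\mu-\mu_n).
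\]
Here $S[\mu]-S[\mu_n]=\int\log w\,d(\mu-\mu_n)+O(N^{-2s})$. By \eqref{pot} and \eqref{pair}, the right side of the display tends to zero.

Put $f_n=(g_n+(\frac\beta2-1)\log w_n)\circ z_n$, and note that $\G_{z_n}=\G_\sigma\circ(h_n\times h_n)+\G_{h_n}$. By Propositions \ref{red} and \ref{crit}, it suffices to show that
\[
X(f_n)-\frac\beta2Q\big(\G_\sigma\circ(h_n\times h_n)\big)-\frac\beta2Q(\G_{h_n})
\]
has type $(K_z,f)$. We treat the three terms in turn.

\textit{Step 2: the linear term.} By \eqref{choice} and \eqref{pot}, $\|f_n-\mathcal V_Nf\|_\infty=o(n^{-s'})$. Theorem \ref{key} gives $\en{X(f_n-\mathcal V_Nf)}\to0$. Since $\varrho^{2N}\to1$ and $\mathcal V_Nf\to f$ in $\ell^2$, Proposition \ref{gauss}(iii) shows that $X(f_n)$ has type $(0,f)$.

\textit{Step 3: the curve.} The maps $h_n$ are uniformly bi-Lipschitz, so composition with them is uniformly bounded on $\A$. For trigonometric polynomials $a$, we have $a\circ h_n\to a\circ h$ in $C^1$. By density, $a\circ h_n\to a\circ h$ in $\A$ for all $a\in\A$. Proposition \ref{nuclear} then gives
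\[
\G_\sigma\circ(h_n\times h_n)\to\G_\sigma\circ(h\times h)=\G_z-\G_h\quad\text{in }\A\pt\A.
\]
The Fej\'er means of $\G_z-\G_h$ converge in the same space. By Proposition \ref{BV}, the second term has type $(K_z-K_h,0)$.

\textit{Step 4: the reparametrization.} Near the diagonal, $\G_{h_n}(x,y)$ is the sum of $-\log\int_0^1h_n'(y+t(x-y))dt$ and a fixed smooth function of $x-y$ and $h_n(x)-h_n(y)$. Hence $|\nabla\G_{h_n}|\le C|e^{ix}-e^{iy}|^{s-1}$, which is square integrable because $s>1/2$. Using $2|kl|\le k^2+l^2$ and dominated convergence, we get
\[
\|K_{h_n}-K_h\|_{\rm HS}\le C\|\nabla(\G_{h_n}-\G_h)\|_{L^2}\to0.
\]
By the last assertion of Proposition \ref{K}, $K_{h_n}^+\to K_h^+$ in trace norm. Thus $K_{h_n}\to K_h$ in $\mathcal R$.

By Bernstein's inequality, the derivatives of $\G_{h_n}$ of any order $q$ are $O(N^q)$. Let $N'=n^{1-\eps/2}$, and let $P$ be the projection onto the indices $|k|\le N'$. For large fixed $q$, deterministically,
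\[
|Q(\G_{h_n})-\langle X,PK_{h_n}PX\rangle|\le Cn^2N^q(N')^{2-q}\to0.
\]
Finally, $\varrho^{2N'}\to1$ and $PK_{h_n}P\to K_h$ in $\mathcal R$. By Proposition \ref{gauss}(iii), the third term has type $(K_h,0)$. Adding the three types finishes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{conv} \& \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{conv}]
Scale so that $\capa(\gamma)=1$, and consider the formal series
\[
\Psi=\exp\Big(-\frac\beta4\sum_{k,l}a_{kl}p_kp_l+\Big(\frac\beta4-\frac12\Big)\sum_{k,l}a_{kl}p_{k+l}\Big)=\sum_\lambda c_\lambda P_\lambda.
\]
Evaluated at the variables $1/(tu_j)$ with $t>1$, it converges uniformly when grouped by degree. By \eqref{grunsky},
\[
|\Psi|^2=\prod_{j<k}\left|\frac{\phi_-(tu_j)-\phi_-(tu_k)}{tu_j-tu_k}\right|^\beta\prod_j|\phi_-'(tu_j)|.
\]
Take expectations, use \eqref{jack}, and let $t\downarrow1$. Since $\gamma$ is rectifiable, $\phi_-(t\,\cdot)$ converges uniformly and $\phi_-'(t\,\cdot)$ converges in $L^1$. This gives the exact formula
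\[
Z_{n,\beta}^{\gamma,0}/Z_{n,\beta}^{\T,0}=\sum_\lambda|c_\lambda|^2\|P_\lambda\|_\alpha^2\,\mathcal N_\lambda(n).
\]
If the left side does not tend to infinity, then $\|\Psi\|_\alpha<\infty$ by Fatou's lemma.

Setting $p_k=0$ for $k>N$ is an orthogonal projection. The squared norm of the projected series is a Gaussian integral. Its quadratic part is given by \eqref{K0}, with $B$ replaced by its $N\times N$ corner $B_N$. By symmetry, the linear part can only increase this integral. Hence $\|B_N\|<1$ and $\det(I-B_NB_N^*)^{-1/2}\le\|\Psi\|_\alpha^2$ for all $N$. It follows that $\|B\|<1$ and $\|B\|_{\rm HS}<\infty$, so $\gamma$ is Weil--Petersson.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $|\partial|$ be the Fourier multiplier $|k|$. It maps $C^{1,s}(\T)$ boundedly to $C^s(\T)$ by Privalov's theorem. In the closure of $C^\infty(\T)$ in $C^{1,s}(\T)$, consider the open set $\mathcal U$ of all $V$ with $w=(1-|\partial|V)/(2\pi)>0$. For $V\in\mathcal U$, the Euler--Lagrange conditions show that $w$ is the equilibrium density.

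Each function $E_n(V)=\log(\bar Z_{n,\beta}^{\T,V}/\bar Z_{n,\beta}^{\T,0})$ is continuous on $\mathcal U$. By Baire's theorem, it suffices to show that $\sup_n|E_n|$ is unbounded in every neighbourhood of every smooth $V\in\mathcal U$.

For such $V$, the equilibrium parametrization $z$ is smooth. Let $\Theta_n$ be the exponent in \eqref{transport} with $g=0$. By Proposition \ref{BV}, it has type $(K_z,f)$ and $\en{\Theta_n}\le C$. Fix $t\in(s,s_\beta)$, and define $W_L$ by $W_L(z(e^{i\theta}))=-L^{-1-t}\cos L\theta$ for integers $L\to\infty$. Then $W_L\to0$ in $C^{1,s}$ and $\int W_Ld\mu=0$.

Adding $W_L$ to $V$ changes $I_V[\mu]$ by $-\frac12\|W_L\|_{1/2}^2=O(L^{-1-2t})$. It changes $w$ by $-|\partial|W_L/(2\pi)$, whose $L^2$-norm is comparable to $L^{-t}$. The first order change of $S[\mu]$ is $-\int W_L|\partial|\log w\,dm=O(L^{-1-t})$. By strict convexity of $x\log x$, the total change of $S[\mu]$ is thus $c_LL^{-2t}$ with $c_L\asymp1$. Therefore
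\begin{equation}\label{pert}
E_n(V+W_L)=\log\E e^{\Theta_n+Y}+\Big(1-\frac\beta2\Big)c_LnL^{-2t}+O(n^2L^{-1-2t}),
\end{equation}
where $Y=\frac\beta2nL^{-1-t}\re p_L$.

Suppose first that $\beta\le4$, so that $t<\frac12$. Take $n=\lfloor L^a\rfloor$ with $2t<a<\frac23(1+t)$. Then $nL^{-1-t}\le n^{-1/2-c}$ for some $c>0$, so $\en Y\to0$ by Theorem \ref{key}. By Proposition \ref{crit}, the first term in \eqref{pert} converges. The second term diverges because $\beta\ne2$ and $a>2t$, and it dominates the third because $a<1$.

Suppose next that $\beta>4$. Choose $t>\frac12$ and $L=n$, so that the last two terms in \eqref{pert} tend to zero. The elementary symmetric function $P_{(1^n)}=u_1\cdots u_n$ is unimodular, and $\langle p_n,P_{(1^n)}\rangle_\alpha=(-1)^{n-1}\alpha$. So \eqref{jack} gives
\begin{equation}\label{bragg}
\E|p_n|\ge\big|\E\,p_n\overline{P_{(1^n)}}\big|=\alpha\,\frac{n!\,\Gamma(\alpha)}{\Gamma(n+\alpha)}\ge cn^{1-2/\beta}.
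\end{equation}
The law of $p_n$ is rotation invariant. Hence $Y$ is symmetric and $\E|Y|\ge cn^{s_\beta-t}\to\infty$. For a small fixed $\delta>0$, the inequalities of Jensen and H\"older give
\[
\tfrac12e^{\delta\E|Y|}\le\E e^{\delta Y}\le\big(\E e^{\Theta_n+Y}\big)^\delta\big(\E e^{-\delta\Theta_n/(1-\delta)}\big)^{1-\delta}\le2\big(\E e^{\Theta_n+Y}\big)^\delta.
\]
Thus $E_n(V+W_n)\to\infty$, which completes the proof.
\end{proof}

\end{document}
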